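# Almost every quadratic Julia set is computable in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Julia set of $z^2+c$ is computable in polynomial time for Lebesgue almost every $c\in\mathbb C$. This answers a question of Dudko and Yampolsky. The proof assumes neither density of hyperbolicity nor that the boundary of the Mandelbrot set has zero area. We also prove that the critical values of the multiplier maps stay a definite distance from the unit disc, uniformly in the period. This answers a question of Belova and Gorbovickis.

## 1. Introduction

Let $f=f_c(z)=z^2+c$, with Julia set $J_c$ and filled Julia set $K$. Let $\mathcal M$ be the Mandelbrot set. We call $J_c$ *poly-time* if there is a Turing machine with an oracle for $c$ that, given $n$ and a dyadic point $z$ with $O(n)$ digits, runs in time polynomial in $n$ and outputs

- $1$ if $\operatorname{dist}(z,J_c)\le 2^{-n}$;
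- $0$ if $\operatorname{dist}(z,J_c)\ge 2\cdot2^{-n}$.

Reading $m$ digits of $c$ costs $m$ steps. As usual, the machine may depend on $c$.

### Previous results

Braverman and Yampolsky showed that $J_c$ can be non-computable [BY1]. Answering Milnor and Shub, they showed that non-computability disappears when one fills the Julia set or blurs the parameter [BY2]. Those algorithms come with no time bound. Indeed, computable Julia sets can have arbitrarily high complexity [BBY, DY3, RY].

Polynomial time is known for hyperbolic maps [B1, R], parabolic maps [B2], maps with non-recurrent critical orbits [D], the Feigenbaum map [DY1], and Collet–Eckmann maps [DY2]. The last result gives polynomial time for almost every *real* $c$.

Dudko [D] conjectured that almost every rational map has a poly-time Julia set. For the complex quadratic family this is Question 2 of Dudko and Yampolsky [DY2]. They note that it would follow if almost every $c\in\mathbb C$ were hyperbolic or Collet–Eckmann, which is an open conjecture.

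### New results

**Theorem A.** *For every $c$ outside a subset of $\partial\mathcal M$ of area zero, $J_c$ is poly-time.*

Call $f_c$ *uniformly repelling* if there is $a>0$ such that every cycle in $\mathbb C$ has multiplier $|\lambda|\ge1+a$. No growth with the period is required. Theorem A follows from the next two theorems and the hyperbolic case.

**Theorem B.** *If $f_c$ is uniformly repelling, then $J_c$ is poly-time.*

For a hyperbolic component $H$ of $\mathcal M$, let $c_H:\mathbb D\to H$ be the inverse of the multiplier map.

**Theorem C.** *There are absolute constants $\delta_*,C>0$ with the following properties.*

1. *No multiplier map, of any period, has a critical value in $\{|\lambda|<1+\delta_*\}$.*
2. *Every $c_H$ extends holomorphically to this disc and satisfies $|c_H-c_H(0)|\le C|c_H'(0)|$ there. In particular, the ratio of the diameter of $H$ to its inradius is uniformly bounded.*
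3. *Outside a subset of $\partial\mathcal M$ of area zero, every $f_c$ is hyperbolic or uniformly repelling.*

Part 1 answers a question in [BG]. Levin [L] had extended $c_H$ beyond the unit disc by an amount exponentially small in the period.

The algorithm behind Theorem B needs no dynamical hypothesis.

**Theorem D.** *There is one algorithm which, given oracles for $c,z\in\overline{B(0,4)}$ and integers $t,B,b\ge2$, runs in time polynomial in $\log t$, $\log B$ and $b$. It outputs an integer $k\le t$ and $2^{-b}$-approximations of $f^k(z)$ and $Df^k(z)$, where either $k=t$ or $|Df^k(z)|\notin[1/B,B]$.*

Accelerated iteration was previously known near a parabolic point [B2] and for the Feigenbaum map [DY1]. Dudko's conjecture for general rational maps is not addressed here.

Section 2 proves Theorem C. Section 3 bounds escape times, using Ye's hyperbolic area method [Y]. Section 4 bounds derivatives along escaping orbits. Section 5 proves Theorem D, and Section 6 proves Theorems B and A.

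### Conventions

Write $c_k=f^k(0)$. The letter $C$ and the sign $\asymp$ involve absolute constants. "Koebe" refers to the one-quarter, growth and distortion theorems.

Hyperbolic metrics have curvature $-1$. For a finite set $P$, $\operatorname{area}_P$ denotes hyperbolic area in $\mathbb C\setminus P$; the total area is $2\pi(|P|-1)$. We use two standard facts.

**(H)** Let $D$ be a compact subset of a simply connected domain $U\ne\mathbb C$, of hyperbolic area greater than $A$. Then there is a finite set $F\subset\partial U$ such that $\operatorname{area}_P(D)>A$ whenever $P$ has points sufficiently close to each point of $F$. (See [Y, §2].)

**(S)** If $F$ is a polynomial, the components of $\{|F|<a\}$ are simply connected.

In compactness arguments we suppress the index $n$ and take all limits along a fixed non-principal ultrafilter. Statements are meant for a set of indices in that ultrafilter. The *frame* $(x,r)$ is the coordinate $\zeta=(z-x)/r$.

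## 2. Multipliers near the unit circle

**Proposition 2.1.** *There is $\delta_0>0$ such that $d\lambda/dc\neq0$ for every cycle with $0<\log|\lambda|<\delta_0$.*

We need the following lemma of Benjamini and Schramm [BS, Lemma 2.3]. For a finite set $Z\subset\mathbb C$ and $w\in Z$, put $\varrho_w=\operatorname{dist}(w,Z\setminus\{w\})$. Then for $N>1$ and $s\ge2$, at most $C(N)|Z|/s$ points $w\in Z$ satisfy
$$\inf_{y\in\mathbb C}\big|Z\cap B(w,N\varrho_w)\setminus B(y,\varrho_w/N)\big|\ge s. \tag{2.1}$$

*Proof of Proposition 2.1.* Suppose there is a sequence of parameters with cycles $(b_k)_{k\in\mathbb Z/p}$ such that $d\lambda/dc=0$ and $0<\delta:=\log|\lambda|\to0$.

**Step 1. An invariant quadratic differential.** This step follows Levin [L] and Epstein [E]. Let $\sigma_k$ be a linearizing coordinate at $b_k$, and put $\gamma_k=(\sigma_k''/\sigma_k')(b_k)$. Define
$$q(z)=\sum_k\Big(\frac1{(z-b_k)^2}+\frac{\gamma_k}{z-b_k}\Big).$$
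Its polar part at $b_k$ is that of $(\sigma_k'/\sigma_k)^2$. We regard $q$ as the quadratic differential $q\,dz^2$.

Let a dot denote $d/dc$. We have $\gamma_k=2b_k\gamma_{k+1}+1/b_k$ and $\dot b_{k+1}=2b_k\dot b_k+1$. Hence
$$0=\dot\lambda/\lambda=\sum\dot b_k/b_k=\sum\gamma_k .$$

The push-forward of $q$ is $(q(z)+q(-z))/4z^2$, as a function of $w=f(z)$. It has the same polar parts as $q$ on the cycle. Its only other possible pole is a simple one at $c$. Both it and $q$ are $O(w^{-2})$ at infinity, so they are equal. That is,
$$f^*q(z)=q(z)+q(-z).$$
Comparing coefficients at infinity gives $q=O(z^{-3})$. In particular $p\ge2$.

Write $\|A\|=\int_A|q|$. By the triangle inequality, $\nu=f_*|q|-|q|$ is a nonnegative measure. Removing small linearizing discs about the cycle shows that its total mass is $2\pi\delta$, the limiting mass of a fundamental annulus. The measures
$$\nu_m=f^m_*|q|-|q|=\sum_{i<m}f^i_*\nu$$
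increase with $m$ and have mass $2\pi m\delta$.

**Step 2. Scales along the cycle.** Let $R_k$ be the radius of the largest disc about $b_k$ on which the branch of $f^{-p}$ fixing $b_k$ is defined. Let $r_k$ be the minimum of $R_k$ and the distance from $b_k$ to the rest of the cycle. We claim that for $0\le i\le p$,
$$|Df^i(b_k)|\,r_k\asymp r_{k+i},\qquad |Df^i(b_k)|\,R_k\asymp R_{k+i}. \tag{2.2}$$

By Koebe, the branch of $f^{-2p}$ fixing $b_{k+i}$ is defined on $B(b_{k+i},r_{k+i}/10)$. So the pullback of this disc to $b_k$ carries the branch of $f^{-p}$. It contains no other cycle point. Thus $|Df^i(b_k)|r_k\ge r_{k+i}/40$. Applying this to the remaining $p-i$ steps gives the reverse inequality. The proof for $R_k$ is the same.

Consequently, for an absolute $\varepsilon>0$, each $f^i$ with $i\le p$ maps $B(b_k,\varepsilon r_k)$ univalently into $B(b_{k+i},r_{k+i}/2)$. The $p$ discs $B(b_l,r_l/2)$ are disjoint. Also $\|A\|\le\|fA\|+\nu(fA)$. Therefore
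$$\|A\|\le\|f^iA\|+2\pi\delta\qquad\text{for }A\subset B(b_k,\varepsilon r_k),\ 0\le i\le p. \tag{2.3}$$

**Step 3. A limit at the smallest scale.** Label the cycle so that $r_0$ is minimal. In the frame $(b_0,r_0)$ the cycle is $1$-separated. It converges to a $1$-separated set $\Lambda\ni0$. Put
$$Q_n(\zeta)=\mu^{-1}r_0^2\,q(b_0+r_0\zeta),$$
with $\mu$ chosen so that $\max_{|\zeta|=1/2}|Q_n|=1$. Cauchy's estimates give $\mu\ge4$ and $|\gamma_0|r_0\le\mu$.

Let $\varphi$ be the branch of $f^{-k}$ from $b_k$ to $b_0$. Then $\gamma_k=\gamma_0\varphi'+\varphi''/\varphi'$ at $b_k$. So $|\gamma_k|r_0\le|\gamma_k|r_k\le C\mu$. Differentiating the partial fractions twice and summing over a $1$-separated set gives
$$|Q_n''(\zeta)|\le C\big(1+\operatorname{dist}(\zeta,\text{cycle})^{-4}\big). \tag{2.4}$$
Hence $Q_n$ converges to a meromorphic function $Q\not\equiv0$ on $\mathbb C$. Its poles lie in $\Lambda$ and have order at most two.

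Let $g$ denote $f^p$ in this frame. Near $0$ it converges to a univalent map $g_\infty$ with $|g_\infty'(0)|=1$. By (2.3), $|Q/g_\infty^*Q|\le1$ near $0$, and equality holds at $0$. The maximum principle gives
$$|g_\infty^*Q|=|Q|\quad\text{near }0. \tag{2.5}$$

**Step 4. The return map tends to the identity.** Fix an absolute $\varepsilon'$ much smaller than $\varepsilon$, and put $D_l=B(b_l,\varepsilon'r_l)$. Let $Z$ consist of the points $b_l$, the points $b_l+\varepsilon'r_l$, and those of $c_1,\dots,c_{2p}$ that lie in no $D_l$. Then $|Z|\le4p$ and $\varrho_{b_l}=\varepsilon'r_l$.

For each integer $N\ge2$, choose $s(N)$ so that (2.1) holds at no more than $2^{-N-1}p$ cycle points. At least half of the indices $k$ satisfy
$$\nu_{2p}(B(b_k,r_k/2))\le8\pi\delta .$$
Choose such a $k\in[0,p)$ for which (2.1), with $s=s(N)$, fails for every $N$.

In the frame $(b_k,r_k)$, the limit of $Z$ then has at most one accumulation point in $\mathbb C$. Let $\Omega$ be the complement of the limit of $Z\cup\bigcup\overline{D_l}$ in this frame. The doubles of the discs $D_l$ are disjoint. Hence $\Omega$ is connected and contains Jordan curves surrounding any given compact set.

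Let $\Phi$ be the branch of $f^{-(k+p)}$ sending $b_k$ to $b_0$. It continues along every path in $\Omega$. Read from the frame $(b_k,r_k)$ to the frame $(b_0,r_0)$, each continuation has a finite nonconstant limit, by (2.2) and Koebe.

Take a small closed disc $A\subset\Omega\cap\{\varepsilon'<|\zeta|<2\varepsilon'\}$. Suppose that a loop in $\Omega$ continues $\Phi|_A$ to a different branch $\tilde\Phi$. Then $\Phi A$ and $\tilde\Phi A$ are disjoint. By the choice of $k$, (2.3) and (2.5),
$$\|\Phi A\|+\|\tilde\Phi A\|\le\|A\|+8\pi\delta\le\|f^{p-k}A\|+10\pi\delta=\|\Phi A\|+o(\mu).$$
The last equality uses $f^{p-k}A=f^{2p}(\Phi A)$. But $\|\tilde\Phi A\|/\mu$ is bounded below, because $Q\not\equiv0$. This is a contradiction.

So $\Phi$ is single-valued along arbitrarily large Jordan curves. By the argument principle it extends univalently inside them. Thus $R_k/r_k\to\infty$, and $R_0/r_0\to\infty$ by (2.2).

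From now on we work in the frame $(b_0,r_0)$. Since $r_0<R_0$, the set $\Lambda$ contains a point of modulus $1$. All $f^i$ with $i\le p$ are univalent on a disc whose radius tends to infinity. They are therefore asymptotically affine, uniformly in $i$. Since $g$ fixes every cycle point, $g\to\mathrm{id}$ on $\mathbb C$.

**Step 5. Symmetries.** Suppose that $f^j$, with $0\le j<p$, sends some bounded sequence to a bounded sequence. By (2.2) and the minimality of $r_0$, the slopes of $f^j$ and $f^{p-j}$ are bounded below in modulus. Their product tends to $1$. Hence $f^j$ converges to an invertible affine map.

These limits form an abelian group $\Gamma$ acting simply transitively on $\Lambda$, and only $j=0$ gives the identity. Since $\Lambda$ is separated, $\Gamma$ consists of isometries. So $\Gamma$ is a nontrivial finite rotation group, or a translation lattice of rank one or two.

Let $X\subset\mathbb C\setminus\Lambda$ be compact and disjoint from its other $\Gamma$-translates. Then $fX,\dots,f^pX$ are disjoint. Indeed, $f^ix=f^{i'}y$ with $i<i'$ would give $g(x)=f^{i'-i}(g(y))$, and hence a nontrivial element of $\Gamma$ taking a point of $X$ into $X$.

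Put $q_i=(f^i)^*q$. The density $|q_i|+|q_{i+1}-q_i|-|q_{i+1}|$ is the pullback of $\nu$ by $f^{i+1}$. Summing over $i$ gives
$$\int_X\Big(|q_0|+\sum_{i<p}|q_{i+1}-q_i|-|q_p|\Big)\le2\pi\delta. \tag{2.6}$$
Both $q_0/\mu$ and $q_p/\mu$ tend to $Q$. By (2.6), $q_i/\mu\to Q$ off $\Lambda$, uniformly in $i\le p$. In particular $Q\,d\zeta^2$ is $\Gamma$-invariant.

**Step 6. Linearization.** Put $u_n=g-\mathrm{id}$ and $w_n=q_p/q_0-1$. Let $O$ be the complement of $\Lambda$ and the zeros of $Q$. Then $w_n\to0$ on $O$. For $|w|\le1$ we have $1+|w|-|1+w|\ge(|w|-\operatorname{Re}w)/2$. So (2.6) gives, for $X\subset O$,
$$\int_X(|w_n|-\operatorname{Re}w_n)\,|Q_n|\le\pi\delta. \tag{2.7}$$

Fix $\zeta_*\in O$ and put $e_n=\delta+|w_n(\zeta_*)|+|u_n(\zeta_*)|$. By (2.7), the negative part of $\operatorname{Re}w_n/e_n$ is locally bounded in $L^1$. Being subharmonic, it is locally bounded. By Harnack's inequality, $w_n/e_n$ converges on $O$ to a holomorphic function $w$.

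Locally on $O$, the function $\int_\zeta^{g(\zeta)}\sqrt{Q_n}$ equals $u_n\sqrt Q\,(1+o(1))$. Its derivative is $(\sqrt{1+w_n}-1)\sqrt{Q_n}$. Hence $u_n/e_n$ is locally bounded on $O$, and therefore on $\mathbb C$. Its limit $u$ is entire, and
$$(u\sqrt Q)'=\tfrac12w\sqrt Q. \tag{2.8}$$
The limits have these properties.

- $u\not\equiv0$. Otherwise $w\equiv0$ and $\delta\le|\lambda-1|=|u_n'(0)|=o(e_n)$, which gives $e_n=o(e_n)$.
- $u$ vanishes on $\Lambda$. It is a $\Gamma$-invariant vector field, because $g$ commutes with each $f^j$.
- $\psi=wQ$ is entire, because $g^*q$ and $q$ have the same polar parts.
- $\int_{\mathbb C/\Gamma}(|w|-\operatorname{Re}w)|Q|<\infty$, by (2.7).

The first two properties exclude rank two. If $\Gamma$ is finite, $Q$ is rational by (2.4). In rank one, rescale so that $\Lambda=2\pi i\mathbb Z$. Then (2.4) shows that $Q$ is a rational function of $y=e^\zeta$, finite at $y=0$ and $y=\infty$.

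**Step 7. The function $w$ vanishes.** Suppose not. Consider the circles $|\zeta|=r$ in the finite case, and the circles $|y|=r$ in rank one. By subharmonicity, the means of $|\psi|$ over these circles are bounded below towards some end. Towards that end, $|Q|$ is asymptotically constant on each circle. The integrability in Step 6 then forces
$$\frac{\operatorname{mean}(|w|-\operatorname{Re}w)}{\operatorname{mean}|w|}\to0$$
along a sequence of circles tending to that end.

The mean of $w$ is a constant Laurent coefficient $w_0$. So $\operatorname{Re}w_0>0$, and $\operatorname{mean}|w|$ is bounded along the sequence. Thus $w$ is holomorphic at the end, with value $w_0\ne0$. Consequently $Q=\psi/w$ does not tend to $0$ there.

In the finite case, (2.8) now gives $u=O(|\zeta|)$. Since $u$ has at least two zeros, $u\equiv0$, a contradiction. In rank one, $\sqrt Q$ tends to a nonzero constant. Then $u\sqrt Q$ is periodic near the end, while its derivative tends to a nonzero constant. This is also impossible.

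**Step 8. The final contradiction.** By (2.8), $Qu^2$ is a nonzero constant. So the zeros of $u$ are simple and are exactly the points of $\Lambda$. If $\Gamma$ were finite, $u$ would vanish at the centre of rotation, which is not in $\Lambda$.

Hence $\Gamma$ has rank one, and $u$ is a multiple of $(y-1)y^m$. Since $Q$ is finite at both ends, $m\in\{0,-1\}$. In either case
$$\frac{u'-u'(0)}u\equiv\pm1. \tag{2.9}$$

Return to the $z$-plane. Put $G=f^p-\mathrm{id}$ and $F=qG^2/(\lambda-1)^2$. Then $F$ is a polynomial equal to $1$ on the cycle. On $W=\{|F-1|<1/2\}$, every zero of $G$ is a cycle point. Therefore
$$\beta=\frac{G'-(\lambda-1)}{G}\,dz$$
is holomorphic on $W$. By (S), it is exact there.

Let $\alpha$ be the segment from $b_0$ to the cycle point $b_j$ that converges to $2\pi i$. On compact sets of the frame, uniformly in $k<p$,
$$G\circ f^k=(1+o(1))\,Df^k\cdot G.$$
Together with $q_k/\mu\to Q$ and the constancy of $Qu^2$, this gives $F\circ f^k\to1$. Together with (2.9), it gives $(f^k)^*\beta\to\pm d\zeta$. These limits hold first off $\Lambda$, and then everywhere by the maximum principle.

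The chain $\sum_{k<p}f^k(\alpha)$ is closed, since $f^k(\alpha)$ runs from $b_k$ to $b_{k+j}$. It lies in $W$. Yet the integral of $\beta$ over it is $p(\pm2\pi i+o(1))\ne0$. This contradicts exactness. ∎

**Lemma 2.2.** *There is $\delta_1>0$ with the following property. If $0$ has period $p$ under $f_c$, then every other cycle of period $p$ has $\log|\lambda|\ge\delta_1$.*

*Proof.* The case $p=1$ is explicit. Otherwise let $P$ be the critical cycle, and let $\Pi:\mathbb D\to\mathbb C\setminus P$ be the universal covering. Let $Y$ be the preimage of the other cycle, and let $d$ be the least hyperbolic distance between distinct points of $Y$.

The surface has area $2\pi(p-1)$ and contains $p$ disjoint embedded discs of radius $d/2$. So $d\le3$. Normalize so that $d$ is attained by $0$ and a point $\xi\in Y$.

The branch of $f^{-p}$ fixing $\Pi(0)$ lifts to a map $\varphi:\mathbb D\to\mathbb D$ with $f^p\Pi\varphi=\Pi$, $\varphi(0)=0$ and $\varphi'(0)=1/\lambda$. If $|\lambda|$ is near $1$, then $\varphi(z)/z$ is near a unimodular constant on compact sets. So arbitrarily many of the points $\xi,\varphi^{-1}\xi,\varphi^{-2}\xi,\dots$ are defined and lie within distance $2d$ of $0$. They belong to $Y$, and they are distinct by the Schwarz lemma. But a ball of radius $2d\le6$ contains only boundedly many $d$-separated points. ∎

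*Proof of Theorem C.* The multiplier is a proper holomorphic function on the curve of cycles of period $p$, with no critical value in $\overline{\mathbb D}$ (Douady–Hubbard–Sullivan; see [M] and [BG, §3.2]). So Proposition 2.1 gives part 1.

Fix a small $\delta>0$. Over $\{|\lambda|<1+2\delta\}$ the multiplier map is a trivial covering, and each sheet contains one hyperbolic component. This extends each $c_H$. Moreover, every cycle with multiplier $\lambda$ in this disc occurs at $c_H(\lambda)$ for some $H$.

We claim that $c_H(\lambda)\notin c_H(\frac12\mathbb D)$ for $|\lambda|\ge1/2$. This is clear if $|\lambda|\le1$. If it failed with $|\lambda|>1$, the corresponding repelling cycle would continue throughout $H$. There $\log|\lambda|$ is positive and harmonic. By Harnack it is at most $6\delta$ at the centre of $H$. This contradicts Lemma 2.2 when $\delta$ is small.

Put $\rho=|c_H'(0)|$. By Koebe, $c_H(\frac12\mathbb D)\supset B(c_H(0),\rho/8)$. Hence
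$$E(\lambda)=\frac{\rho\lambda}{c_H(\lambda)-c_H(0)}$$
is holomorphic, zero-free and bounded by $16$, with $|E(0)|=1$. Harnack's inequality for $\log(16/|E|)$ bounds $|E|$ below on $\{|\lambda|<1+\delta\}$. This proves part 2, with $\delta_*=\delta$.

For part 3, the parameters with a neutral cycle form a null subset of $\partial\mathcal M$. Let $S$ be the set of the remaining parameters that are neither hyperbolic nor uniformly repelling. Each $c\in S$ has infinitely many cycles with $|\lambda|<1+\delta_*$. So $|c-c_H(0)|\le C|c_H'(0)|$ for infinitely many $H$.

The discs $B(c_H(0),|c_H'(0)|/4)\subset H$ are disjoint and miss $S$. Their radii therefore tend to zero. Thus $c\in\partial\mathcal M$, and $c$ is not a density point of $S$. By the Lebesgue density theorem, $S$ has area zero. ∎

## 3. Escape times

In this section $c\in\mathcal M$ is fixed, and every cycle has $|\lambda|\ge1+a$, where $0<a<1$.

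**Proposition 3.1.** *Suppose that a sequence of positive iterates of $f$, read in a sequence of frames, converges near $0$ to a map $h$ with $h(0)=0$. Then $|h'(0)|>1$.*

*Proof.* If $h\neq\mathrm{id}$, this follows from Hurwitz's theorem. Suppose that $h=\mathrm{id}$.

Then for some $\varepsilon_n\to0$ there are $p\ge1$ and discs $B(x,r)$ such that $g=f^p$ is univalent on $B(x,2r)$ and $|g-\mathrm{id}|\le\varepsilon_nr$ on $B(x,r)$. For each $n$, choose $p$ minimal over all such discs.

Let $r'$ be the largest radius such that $|g'-1|<a$ on $B(x,r')$. By Koebe, $r'\ge3r/2$. We use the frame $(x,r')$. The limit of $g$ on the unit disc fixes $0$ with derivative $1$, so by Hurwitz it is the identity.

Let $E$ be the largest domain containing $0$ on which $g\to\mathrm{id}$ locally uniformly. It is simply connected by the maximum principle. By the choice of $r'$, $E\ne\mathbb C$.

*Overlaps.* The set $P=\{c_1,\dots,c_p\}$ accumulates on every point of $\partial E$. Otherwise some disc about a boundary point would carry a univalent branch of $g^{-1}$ that tends to the identity on an open subset. That branch would tend to the identity on the whole disc, so the disc would lie in $E$.

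Put $P'=\{c_1,\dots,c_{2p}\}$. For $k<p$, the map $f^k$ is a covering over $\mathbb C\setminus P'$, and $f^{-k}P'\supset P$. So for compact $D\subset E$,
$$\operatorname{area}_{P'}(f^kD)\ge\operatorname{area}_P(D).$$
The total $P'$-area is less than $4\pi p$. Suppose that $D$ has hyperbolic area greater than $4\pi$ in $E$. By (H), $f^kz=f^lw$ for some $z,w\in D$ and $0\le k<l<p$. Applying $f^{p-k}$ gives
$$g(z)=f^j(g(w)),\qquad 0<j<p. \tag{3.1}$$

*A group of limits.* Consider any sequence $0\le j<p$ for which $f^j$ sends a sequence converging in $E$ to another such sequence. Both $f^j$ and $f^{p-j}$ are univalent on compact subsets of $E$, and their composition tends to the identity. Neither can tend to a constant in $E$, since $f$ has no attracting cycle. So they have univalent limits.

These limits map $E$ into $E$, because $g$ commutes with $f$ and $E$ is maximal. They are therefore mutually inverse automorphisms of $E$. All such limits form an abelian group $\Gamma$. By Hurwitz, $\Gamma$ has no elliptic element.

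We claim that $f^j\to\mathrm{id}$ on $E$ for some sequence $0<j<p$. If not, then $\min_{0<j<p}\sup_{|\zeta|\le1/2}|f^j-\mathrm{id}|$ is bounded below. So $\Gamma$ is discrete, hence trivial or infinite cyclic, and $E/\Gamma$ has infinite area. Take $D$ of area greater than $4\pi$ in the interior of a fundamental domain. Then (3.1) produces a sequence $0<j<p$ whose limit is the identity. This proves the claim. Replacing $j$ by $p-j$ if necessary, we may assume $j\le p/2$.

*Contradicting minimality.* Put $u=f^p-\mathrm{id}$ and $v=f^j-\mathrm{id}$. By minimality of $p$, there is $y\in B(x,r)$ with $|u(y)|<|v(y)|$. Put $y_k=f^ky$. For $k\le p$, the map $f^k$ is univalent on a fixed neighbourhood of $y$ in the frame, and it commutes with $f^j$ and $f^p$. Koebe therefore gives, uniformly in $k\le p$,
$$|u(y_k)|\le(1+o(1))|v(y_k)|,\qquad v'=o(1)\ \text{ on }B(y_k,2|v(y_k)|).$$

The chain of straight segments
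$$\sum_{0\le k<p}[y_k,y_{k+j}]-\sum_{0\le k<j}[y_k,y_{k+p}]$$
is closed and lies in $\{|v'|<a\}$. The function $v$ has no zeros there. By (S), the integral of $dz/v$ over the chain vanishes. But the first sum contributes $p(1+o(1))$, while the second contributes at most $j(1+o(1))$ in modulus. This contradicts $j\le p/2$. ∎

Let $V_t=f^{-t}(B(0,4))$. These are nested Jordan domains. Let $\rho_t$ be the hyperbolic density of $V_t$.

**Proposition 3.2.** *There is an integer $M=M(c)\ge2$ such that $\rho_{MT}\ge2\rho_T$ on $V_{MT}$ for all $T\ge1$.*

*Proof.* Suppose that $\rho_{M_nT_n}(z_n)<2\rho_{T_n}(z_n)$ with $M_n\to\infty$. Call a sequence of nonnegative integers a *time* if it is $O(T)$.

*Limit domains.* Call a sequence $x$ *stagnant* if it lies in $V_{mT}$ for every fixed $m$, and for some $m_0$
$$\sup_m\lim_n\frac{\rho_{mT}(x)}{\rho_{m_0T}(x)}<\infty .$$
The sequence $z$ is stagnant.

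Let $x$ be stagnant, and use the frame $(x,1/\rho_{m_0T}(x))$. Let first $n$ and then $m$ tend to infinity. The normalized Riemann maps of $(V_{mT},x)$ converge to the Riemann map of a simply connected domain $U\ne\mathbb C$. We call $U$ a *limit domain*. By Carathéodory's theorem, it is the largest domain containing $0$ whose compact subsets lie in every $V_{mT}$.

A sequence $y$ converges in this frame to a point of $U$ exactly when
$$\sup_m\lim_n\operatorname{dist}_{V_{mT}}(x,y)<\infty .$$
Such a sequence is stagnant and has the same limit domain, up to an affine change of frame.

Suppose that $k$ is a time and $f^kx$ is stagnant, with limit domain $U'$. By the Schwarz lemma, $f^k$ converges to a holomorphic map $U\to U'$. We call this map a *transition*. It is a *return* if $U'=U$ and $k\ge1$.

In Riemann coordinates centred at $0$ and $c$, the map $f:V_{t+1}\to V_t$ is $z^2$. So if the critical point is stagnant, then $c$ is stagnant, and $f$ gives a transition with a critical point.

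**Claim.** *Let $D$ be a compact subset of a limit domain $U$, of hyperbolic area greater than $5\pi$. Then there is a transition $F:U\to U'$ such that one of the following holds.*

1. *Some return $h$ of $U'$ satisfies $h(FD)\cap FD\neq\emptyset$.*
2. *$U'$ contains the critical point, within hyperbolic distance $\operatorname{diam}_UD$ of $FD$.*

To prove the claim, let $\Delta$ be a disc about a point of $\partial U$. Suppose that $f^{mT}$ omitted $\pm4$ on $\Delta$ for every $m$. By Schottky's theorem these maps would be bounded on compact subsets of $\Delta$, uniformly in $m$. Those subsets would then lie in every $V_{mT}$, giving $\Delta\subset U$. So some point of $\Delta$ lands on $\pm4$ after a time.

Choose finitely many such points as in (H). Let $P$ be the union of their orbits up to $\pm4$. Then
$$\operatorname{area}_P(D)>5\pi,\qquad |P|=O(T),\qquad P\cap V_{m_1T}=\emptyset\ \text{ for some }m_1.$$

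We now use Ye's argument. Put $P'=P\cup\{c,f(4)\}$. If $f$ is injective on $A$, then $\operatorname{area}_P(A)\le\operatorname{area}_{P'}(fA)$. The nonnegative measure $\operatorname{area}_{P'}-\operatorname{area}_P$ has mass at most $4\pi$.

Let $k$ be maximal such that $f^k$ is injective on $D$ and $D,fD,\dots,f^kD$ are disjoint. Telescoping shows that each of these sets has $P$-area greater than $\pi$. Hence $k\le2|P|$, so $k$ is a time. Also $f^kD$ has area greater than $\pi$ in $V_{m_1T}$.

So at some $y\in D$, the derivative of $f^k$, measured from the metric of $U$ to that of $V_{m_1T}$, is bounded below. Measured in any $V_{mT}$ instead, it is at most $1+o(1)$. Therefore $f^ky$ is stagnant, and $f^k$ gives a transition $F:U\to U'$.

By maximality of $k$ there are two cases. If $f^{k+1}D$ meets $f^iD$ for some $i\le k$, then $f^{k+1-i}$ gives alternative 1. Otherwise $f^kD$ contains two points $\pm w$. By symmetry their hyperbolic midpoint in every $V_{mT}$ is $0$, which gives alternative 2. The claim is proved.

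*The least displacement.* Let $\ell$ be the infimum of $\operatorname{dist}_U(y,gy)$ over all limit domains $U$, returns $g$ and points $y\in U$.

We have $\ell<\infty$. Indeed, apply the claim. If alternative 2 occurs, apply it again to the limit domain of $c$. Either outcome now gives a return.

We also have $\ell>0$. Otherwise take returns with displacement tending to $0$ at points $y$, and rescale them in the frames $(y,\operatorname{dist}(y,\partial U))$. By the Schwarz lemma, the limit fixes $0$ with derivative of modulus at most $1$. By a diagonal argument, it is a limit of rescaled iterates of $f$. This contradicts Proposition 3.1.

Take a sequence $(U,g,y)$ whose displacements tend to $\ell$. Identify $U$ with the right half-plane so that $y=1$ and $g(1)>1$. Every transition $F:U\to U'$ satisfies $Fg=g'F$, where $g'$ is the return of $U'$ with the same time as $g$. Hence
$$\operatorname{dist}_{U'}(F(y),F(gy))\ge\ell .$$
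By the equality case of the Schwarz lemma, every sequence of transitions from $U$ converges to an isometry, after normalizing the target. In particular $g$ converges to an automorphism whose least displacement is $\ell$ and is attained at $1$. This automorphism is $\zeta\mapsto e^\ell\zeta$.

Apply the claim to
$$D=\{1\le|\zeta|\le e^{\ell/2},\ |\arg\zeta|\le\pi/2-\eta\},$$
with $\eta$ so small that the area exceeds $5\pi$. Choose coordinates on $U'$ so that $F\to\mathrm{id}$.

In alternative 2, the transition $f\circ F$ has a critical point in a fixed compact set. This is impossible, since it converges to an isometry.

In alternative 1, $h\circ F$ and hence $h$ converge to an automorphism. It commutes with $\zeta\mapsto e^\ell\zeta$, so it is a dilation. It takes a point of $D$ into $D$, so it moves $1$ by at most $\ell/2$. This contradicts the definition of $\ell$. ∎

**Corollary 3.3.** *There is $C_c$ such that $\operatorname{dist}(z,K)\ge2^{-n}$, with $n\ge1$, implies $|f^t(z)|\ge4$ for some $t\le2^{C_cn}$. Also $K=J_c$.*

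*Proof.* Proposition 3.2 gives $\rho_{M^i}\ge2^{i-1}$ on $V_{M^i}$. So $K$ has empty interior.

Suppose that $z\in V_t$ with $t\ge3$. Harnack's inequality for the Green function of $K$ gives $B(z,2^{-n-1})\subset V_{t-3}$. Hence $\rho_{t-3}(z)\le2^{n+2}$, and $t-3<M^{n+4}$. ∎

## 4. Lower bounds for derivatives

Put $v_j=f^j(c)=c_{j+1}$ and $d_j=|Df^j(c)|$.

Let $z_0,\dots,z_t$ be an orbit with $Df^t(z_0)\ne0$. For $j\le t$, let $\varphi_j$ be the branch of $f^{-j}$ sending $z_t$ to $z_{t-j}$. Let $R_j$ be the radius of the largest disc about $z_t$ on which $\varphi_j$ is defined. Thus $\infty=R_0\ge R_1\ge\dots\ge R_t>0$. The only obstruction to a further pullback is the critical value. Hence
$$R_{j+1}<R_j\ \Longrightarrow\ |v_j-z_t|=R_{j+1}\ \text{ and }\ \varphi_j(v_j)=c. \tag{4.1}$$

Call $j<t$ *good* if $R_j\ge(1+1/t)R_{j+1}$. The index $0$ is good. If $j<i\le t$ and no good index lies strictly between them, then $R_{j+1}\le eR_i$.

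For now, $\lesssim$ and $\approx$ allow factors $(2t)^C$. For good $j$, Koebe and (4.1) give the following.

**(G)** We have $d_j\approx|Df^j(z_{t-j})|$. The set $\varphi_j(B(z_t,R_{j+1}))$ lies in a disc about $c$ of radius $\lesssim R_{j+1}/d_j$. The map $f^j$ is univalent on a disc about $c$ of radius $\gtrsim R_{j+1}/d_j$.

The next lemma sharpens the bound $\liminf t^{-1}\log d_t\ge0$ of Levin, Przytycki and Shen [LPS].

**Lemma 4.1.** *If $f$ has no attracting cycle in $\mathbb C$, then $d_t\ge\exp(-C\log^2(2t))$ for all $t\ge1$.*

*Proof.* Take $z_k=v_k$. Let $j$ be the largest good index less than $t/2$. Let $i$ be the next good index, or $t$ if there is none. Thus $i\ge t/2$.

Put $\Delta=B(z_t,(1-\frac1{4t})R_i)$. The maps $\varphi_0,\dots,\varphi_i$ have distortion $\lesssim1$ on $\Delta$. The set $\varphi_i\Delta$ contains discs of radius $\gtrsim R_i/d_i$ about both $c$ and $\varphi_i(z_t)$.

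The map $f^{i-j}$ sends $\varphi_i\Delta$ onto $\varphi_j\Delta$. By (G), this image lies in a disc about $c$ of radius $\lesssim R_i/d_j$. There is no attracting cycle, so the image is not compactly contained in $\varphi_i\Delta$. Hence $d_i\gtrsim d_j$.

Suppose that $l=t-i>0$. Since $l\le i$, the map $f^l$ sends $\varphi_i\Delta$ onto $\varphi_{i-l}\Delta$ with distortion $\lesssim1$. The image has diameter $\lesssim d_lR_i/d_i$ and contains $f^l(c)=\varphi_i(z_t)$. For the same reason as before, $d_l\gtrsim1$. Also $d_t=d_l|Df^i(v_l)|\approx d_ld_i$.

In all cases $d_t\ge(2t)^{-C}d_j$ with $j<t/2$. The lemma follows by induction. ∎

For $c\in\mathcal M$, the map $f$ is a local isometry of the hyperbolic metric of $\mathbb C\setminus K$. The density of this metric is $\asymp1/\operatorname{dist}(w,K)$ for $|w|\le20$, and $\asymp1/(|w|\log|w|)$ for $|w|\ge3$. So for $z\notin K$ with $|z|\le20$,
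$$|Df^k(z)|\operatorname{dist}(z,K)\asymp\begin{cases}\operatorname{dist}(f^kz,K)&\text{if }|f^kz|\le20,\\ |f^kz|\log|f^kz|&\text{if }|f^kz|\ge3.\end{cases} \tag{4.2}$$

**Proposition 4.2.** *Let $c\in\mathcal M$, and suppose that $f$ has no attracting cycle in $\mathbb C$. Let $z_0,\dots,z_N$ be an orbit in $B(0,20)\setminus K$, with $N\ge1$. Put $s_k=\operatorname{dist}(z_k,K)$ and $L=2+\log N+|\log s_0|$. Then $s_k\ge\exp(-CL^3)$ for all $k\le N$.*

*Proof.* Now $\lesssim$ and $\approx$ allow factors $e^{CL}$. Put $Y=\exp(C_1L^2)$, with $C_1$ a sufficiently large absolute constant.

*Predecessors.* Fix $t\in[1,N]$ and consider the orbit $z_0,\dots,z_t$. The postcritical set lies in $K$, so $R_t\ge s_t$. The branch $\varphi_t$ omits $0$, so Koebe and (4.2) give $R_t\lesssim s_t$.

Let $j$ be the last good index, so that $R_{j+1}\approx s_t$. Call $l=t-j-1$ the *predecessor* of $t$. By (G) and (4.2), $d_j\approx s_t/s_{l+1}$ and
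$$|z_l|^2=|z_{l+1}-c|\lesssim s_{l+1}\asymp|z_l|s_l .$$
Since $0\in K$, we also have $|z_l|\ge s_l$. Hence
$$|z_l|\approx s_l,\qquad d_j\approx s_t/s_l^2,\qquad f^j\text{ is univalent on }B(c,s_l^2/Y). \tag{4.3}$$
In particular, Lemma 4.1 gives $s_t\ge s_l^2/Y$.

Suppose that $t$ is itself a predecessor. Then $|c_{j+1}|\le|z_t|+R_{j+1}\lesssim s_t$. Apply Lemma 4.1 to
$$d_{j+1}=2|c_{j+1}|d_j\approx|c_{j+1}|\,s_t/s_l^2 .$$
This gives $s_t\ge s_l/Y$. If moreover $s_t\le s_l$, it gives
$$s_l/Y\le|c_{j+1}|\le Ys_l. \tag{4.4}$$

For $1\le k\le j$, the map $f^{k-1}$ is univalent and omits $0$ on the disc in (4.3). So $|c_k|\ge d_{k-1}s_l^2/(4Y)$. Multiply by $2|c_k|$ and use $d_k\ge1/Y$ to get
$$|c_k|\ge s_l/(3Y)\qquad(1\le k\le j). \tag{4.5}$$

*Counting scales.* Starting from any $t\geq 1$, form the chain of predecessors $t>t_1>t_2>\dots$, which ends at $0$. Put $r_i=s_0Y^{-10i}$, and suppose that $s_{t_1}<r_m$.

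For each $i\in[1,m]$ there are consecutive predecessors $l<t'$ in the chain with $s_{t'}<r_i\le s_l$. Then $s_l\le Yr_i$. Put $n_i=t'-l\le N$. By (4.3)–(4.5):

- $|c_{n_i}|\le Y^2r_i$;
- $|c_k|\ge r_i/(3Y)$ for $1\le k\le n_i$;
- $f^{n_i-1}$ is univalent on $B(c,r_i^2/Y)$.

The first two statements give $n_{i+1}>n_i$. The point $c_{n_{i+1}+1}$ lies within $Y^{-16}r_i^2$ of $c$. By the third statement and Koebe,
$$|c_{n_{i+1}+k}|\ge|c_k|/2\ge r_i/(6Y)\qquad(1\le k<n_i).$$
Therefore $n_{i+2}\ge n_{i+1}+n_i$, which forces $m\le CL$.

So $s_{t_1}\ge s_0Y^{-CL}$. Finally $s_t\ge s_{t_1}^2/Y\ge\exp(-CL^3)$. ∎

## 5. Fast iteration

In this section $c$ is arbitrary, and $s_k$ denotes $|Df^k(z_0)|$. An orbit $z_0,\dots,z_t$ is *$B$-tame* if $1/B\le s_k\le B$ for all $k\le t$.

The key fact is that logarithmically many points of the critical orbit control the univalence of long iterates.

**Lemma 5.1.** *There is an absolute constant $C$ with the following property. Let $z_0,\dots,z_t$ be $B$-tame, with $1\le t\le2^\ell$ and $\ell,B\ge2$. Put $B'=(2^\ell B)^C$ and $\eta=1/B'$.*

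*Call the following points* landmarks: *$0$, $c$, and each $v_{2^m}$ with $2^m<t$ for which $v_0,\dots,v_{2^m}$ is $B'$-tame. Let $\Lambda$ be a finite set with a point within $\eta$ of each landmark. Put $\omega(z)=\operatorname{dist}(z,\Lambda)+\eta$.*

*If $\omega(z_k)\ge rs_k$ for all $k<t$, then $f^t$ is univalent on $B(z_0,r/\ell^C)$.*

*Proof.* Suppose first that $r\le4\eta B$. Tameness gives $|z_k|\ge1/(2B^2)$ for $k<t$. For another orbit $(y_k)$,
$$y_{k+1}-z_{k+1}=2z_k(y_k-z_k)\Big(1+\frac{y_k-z_k}{2z_k}\Big).$$
If $|y_0-z_0|<r$, induction gives $|y_k-z_k|\le2rs_k$, because each fraction has modulus at most $8\eta B^4\le2^{-\ell-1}$. So the image of $B(z_0,r)$ at each time $k<t$ lies in $B(z_k,|z_k|)$, where $f$ is injective.

Now suppose that $r>4\eta B$. Then each $z_k$ with $k<t$ is at distance at least $rs_k/2$ from every landmark. Put $T=t-1$, and use the notation $\varphi_j,R_j$ for the orbit $z_0,\dots,z_T$. Put $R=rs_T/\ell^{C_1}$, with $C_1$ large. Since $f$ is injective on $B(z_T,R)$, it suffices by Koebe to show $R_T\ge R$.

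Suppose not. Then $\tau(\rho)=\max\{j:R_j\ge\rho\}$ is non-increasing on $[R,2R]$, with values in $[0,T)$.

Divide $[R,2R]$ into $\ell+2$ equal intervals. On one of them, say $[\rho_1,\rho_2]$, we have $\tau(\rho_2)\ge\tau(\rho_1)/2$. Divide its first half into $2^\ell$ equal intervals. On one of these, say $[\rho,\rho']$, the function $\tau$ has a constant value $j$. By (4.1),
$$|v_j-z_T|<\rho,\qquad\varphi_i(v_j)=v_{j-i}\quad(i\le j).$$

Koebe on $B(z_T,\rho')$ shows that $|\varphi_i'(v_j)|$ and $|\varphi_i'(z_T)|$ differ by a factor $2^{O(\ell)}$ for all $i\le j$. Hence $v_0,\dots,v_j$ is $B'$-tame.

Choose $i\le j/2$ so that $j-i$ is zero or a power of two. Then $v_{j-i}$ is a landmark. Since $\tau(\rho_2)\ge j/2$, the branch $\varphi_i$ is defined on the larger disc $B(z_T,\rho_2)$. Koebe on that disc gives
$$|v_{j-i}-z_{T-i}|\le O(\ell^2)\,R\,s_{T-i}/s_T<rs_{T-i}/2 .$$
This contradicts the lower bound on the distance to the landmarks. ∎

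*Proof of Theorem D.* Put $z_0=z$, and define
$$\ell=\max(2,\lceil\log_2t\rceil),\qquad\theta=\frac1{20\ell},\qquad B_*=\big(2B(8B^2)^\ell\big)^2 .$$
"Polynomial" below means polynomial in $\ell$ and $\log B$.

Assume for now that we have a set $\Lambda$ of $O(\ell)$ points as in Lemma 5.1, for the tameness bound $B_*$. Put $a_k=\omega(z_k)/s_k$. Let $\kappa=\ell^{-C_2}$, with $C_2$ a large absolute constant.

**The procedure.** We move along the orbit by *jumps* of levels $0,\dots,\ell$. A jump of level $0$ applies $f$ once.

For each level $m\ge1$ we keep a table of *records*. A record consists of an earlier orbit point $x$, a length $n$, and a polynomial approximating $f^n$ near $x$. A jump of level $m$ from time $i$ is made as follows.

- If a level-$m$ record has $|z_i-x|\le\theta\kappa\,\omega(x)$, use it to advance by its length.
- Otherwise make jumps of level $m-1$ until the current time $j$ satisfies $j-i\ge2^m$ or $a_j\le(1-2\theta)a_i$. Then store a record with $x=z_i$ and $n=j-i$.

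Whenever a new time $j$ is reached, and before anything is stored, halt the whole computation if $s_j\notin[1/B,B]$.

The numerical tests are made with slack. They succeed only when the stated condition holds. They must succeed when, respectively,
$$|z_i-x|\le\theta\kappa\,\omega(x)/2,\qquad a_j\le(1-3\theta)a_i,\qquad s_j\notin[1/(2B),2B].$$

The main loop runs through $m=\ell,\ell-1,\dots,0$. It makes level-$m$ jumps as long as at least $2^{m+1}-1$ of the $t$ steps remain.

**Invariants.** We claim that every level-$m$ jump from $i$ to $j$ satisfies:

1. $j-i<2^{m+1}$;
2. $j-i\ge2^m$ or $a_j\le(1-\theta)a_i$;
3. $a_k\ge(1-5\theta)^ma_i$ for $i\le k<j$;
4. $(8B^2)^{-m}\le s_k/s_i\le(8B^2)^m$ for $i\le k<j$.

These are trivial for $m=0$. By induction, a jump that creates a record satisfies them with better constants: $1-2\theta$ in (2), $(1-3\theta)(1-5\theta)^{m-1}$ in (3), and $4B^2(8B^2)^{m-1}$ in (4).

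In particular, each recorded orbit is $B_*$-tame, and Lemma 5.1 applies to it with $r=\frac34\omega(x)$. By Koebe and the choice of $\kappa$,
$$\Big|\frac{Df^k(y)}{Df^k(x)}-1\Big|\le\frac\theta{10}\qquad\text{for }k\le n,\ |y-x|\le2\kappa\,\omega(x). \tag{5.1}$$

Put $A_k(y)=\omega(f^ky)/(\omega(y)|Df^k(y)|)$. The function $\omega$ is $1$-Lipschitz. So when the record is used at a point $y$,
$$A_k(y)=(A_k(x)\pm2\theta\kappa)(1\pm\theta/5)\qquad(k\le n).$$
Together with (5.1), this gives (1)–(4) for jumps that use a record.

**The number of jumps.** Until the computation halts, $|\log s_k|$, $\log^+|z_k|$ and $|\log a_k|$ are polynomially bounded. By (2), any run of consecutive level-$m$ jumps shorter than $2^m$ has polynomial length. So creating one record takes polynomially many jumps of the level below. The main loop also makes polynomially many jumps.

A new base point $x'$ satisfies $|x'-x|>\theta\kappa\,\omega(x)/2$ for every earlier base point $x$ of its level. Group the base points by their nearest point of $\Lambda$ and by $\lfloor\log_2\omega(x)\rfloor$. There are polynomially many groups. By comparing areas, each group has $O((\theta\kappa)^{-2})$ members. Thus the number of records is polynomial, and so is the total number of jumps.

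**The stored polynomials.** Put $\kappa_m=\kappa(1-10\theta)^m\ge\kappa/2$. The polynomial of a level-$m$ record will approximate $f^n$ on the closed disc of radius $\kappa_m\omega(x)$ about $x$.

Suppose that one of its constituent jumps starts at $z_k$ and has a record with base point $x'$. By (5.1) and $a_k\ge(1-3\theta)a_i$, the image of our disc at that moment lies within
$$\frac{1+\theta/10}{1-3\theta}\,\kappa_m\omega(z_k)+\theta\kappa\,\omega(x')\le(1-\theta)\kappa_{m-1}\omega(x')$$
of $x'$. So we can evaluate $f^n$ on our whole disc by applying the stored polynomials of level $m-1$ in turn. At level $0$ we use $f$ itself.

Evaluate at $D$ equally spaced points of the boundary circle, and interpolate by a polynomial of degree less than $D$. The error on the disc is at most
$$D\big(\text{evaluation error}+2^{1-D}\sup|f^n|\big),$$
where the supremum is over the doubled disc.

By (5.1), all the suprema and Lipschitz constants involved have polynomially bounded logarithms. So each level loses polynomially many bits, plus $O(\log D)$, and these losses add over the $\ell$ levels. Advancing the orbit point through polynomially many jumps also loses only polynomially many bits. Derivatives are obtained from the stored polynomials, with errors controlled by Cauchy's estimate.

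Hence it suffices to take $D$ and the working precision polynomial in $\ell$, $\log B$ and $b$. The slack above absorbs the rounding errors.

**The landmarks.** Compute $v_1,v_2,v_4,\dots$ in order. To obtain $v_{2^m}$, run the procedure from $c$ for $2^m$ steps, with derivative bound $B'=(2^\ell B_*)^C$. For this run use $0$, $c$ and all the previously computed $v_{2^i}$. This list contains every possible landmark for an orbit of that length.

If the run halts because of the derivative, then $v_0,\dots,v_{2^m}$ is not $B'$-tame, and no further landmark is needed. Each run starts afresh from $c$, so errors do not accumulate between runs. One polynomial accuracy therefore suffices for all of these $O(\ell)$ runs. ∎

## 6. Proof of Theorems B and A

*Proof of Theorem B.* If $c\notin\mathcal M$, then $f$ is hyperbolic and [B1, R] apply. So let $c\in\mathcal M$. Then $K=J_c\subset\overline{B(0,2)}$.

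Let $|z|\le4$ and $\varepsilon=2^{-m}$ with $m\ge1$. By Corollary 3.3, Proposition 4.2 and (4.2), there is an integer $A=A(c)$ with the following property. If $\operatorname{dist}(z,K)\ge\varepsilon$, then the orbit of $z$ reaches $\{|w|\ge4\}$ within $t=2^{Am}$ steps, and until then it is $B$-tame with $B=2^{Am^3}$.

Run the algorithm of Theorem D with these $t$ and $B$, and let $k$ be its output. If $\operatorname{dist}(z,K)\ge\varepsilon$, then $|f^kz|\ge4$. From the computed value of $f^kz$ we can certify one of two statements.

- $|f^kz|<4$. Then $\operatorname{dist}(z,K)<\varepsilon$.
- $|f^kz|>3$. Then (4.2) gives $\operatorname{dist}(z,K)$ up to an absolute factor.

In either case we obtain $\operatorname{dist}(z,J_c)+\varepsilon$ up to an absolute factor $C_0\ge1$, in time polynomial in $m$.

Now take an input $(z,n)$. If $|z|>3$, output $0$. Otherwise choose $m=n+O(1)$ with $2C_0^2\varepsilon<2^{-n-1}$. Compute the estimate at the $O(1)$ points of the grid $\varepsilon\mathbb Z[i]$ that lie within $\frac32 2^{-n}$ of $z$. Output $1$ exactly when some estimate is at most $2C_0\varepsilon$.

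If $\operatorname{dist}(z,J_c)\le2^{-n}$, one of these grid points is within $\varepsilon$ of $J_c$, so the output is $1$. Conversely, if the output is $1$, then
$$\operatorname{dist}(z,J_c)\le\tfrac32 2^{-n}+2C_0^2\varepsilon<2\cdot2^{-n}.$$
So the output is correct. The only non-uniform information used is the integer $A$, and the exponent in the running time is absolute. ∎

*Proof of Theorem A.* By Theorem C(3), outside a null subset of $\partial\mathcal M$ every $f_c$ is hyperbolic or uniformly repelling. Apply [B1, R] in the first case and Theorem B in the second. ∎
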